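\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\B}{\mathbf B}
\newcommand{\ff}{\mathbf f}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\rl}{\mathsf Q}
\newcommand{\tR}{\widetilde R}
\newcommand{\tI}{\widetilde I}
\newcommand{\La}{\Lambda}
\newcommand{\tLa}{\widetilde\Lambda}
\newcommand{\de}{\mathfrak d}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
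\newcommand{\bi}{\mathbf i}
\newcommand{\ba}{\mathbf a}
\newcommand{\bfm}{\mathbf m}
\newcommand{\bg}{{\boldsymbol\gamma}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\lc}{lc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Newt}{Newt}

\begin{document}

\title[Real elements and Leclerc's conjecture]{Real elements of upper global bases\\ and Leclerc's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Leclerc's conjecture on the product of a real element and an arbitrary element of the upper global basis, for every symmetrizable Kac--Moody algebra. The conjecture was known for symmetric Cartan matrices. In general, an element of the basis is the twisted class of a simple module over a symmetric quiver Hecke algebra with an automorphism. We show that the element is real if and only if this module is real. The affinization of the module and its R-matrices then give the conjecture.
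\end{abstract}

\maketitle

\section*{Introduction}

Let $\g$ be a symmetrizable Kac--Moody algebra and $\B$ the \emph{upper global basis} (or \emph{dual canonical basis}) of $U_q^-(\g)$. Berenstein and Zelevinsky (\cite{BZ}) expected that two elements of $\B$ $q$-commute exactly when their product lies in $q^{\Z}\B$. Leclerc (\cite{Le}) disproved this by finding elements whose square is not in $q^\Z\B$. He called $b\in\B$ \emph{real} if $b^2\in q^\Z\B$, and proposed the following replacement for all finite types.

\begin{conjecture}[{\cite[Conj.\ 1]{Le}}]
Let $b,b'\in\B$. If $b$ is real and $bb'\notin q^\Z\B$, then
$$bb'=q^m b_-+q^s b_++\sum_{u\in\B\setminus\{b_-,b_+\}}\gamma_u(q)\,u$$
with distinct $b_-,b_+\in\B$, integers $m<s$, and $\gamma_u(q)\in q^{m+1}\Z[q]\cap q^{s-1}\Z[q^{-1}]$.
\end{conjecture}

For symmetric Cartan matrices this is a theorem of Kang--Kashiwara--Kim--Oh (\cite{KKKO15,KKKO18}). Their proof rests on two facts.
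\begin{itemize}
\item The basis $\B$ consists of the classes of the self-dual simple modules over a quiver Hecke algebra (\cite{R,VV}).
\item These modules have affinizations, and hence R-matrices (\cite{KKK}).
\end{itemize}
Kashiwara and Park (\cite{KP}) showed that the second fact needs no symmetry of the algebra once a single module is given: a real simple module with an affinization has normalized R-matrices, and its product with any simple module has a simple head and a simple socle.

For a non-symmetric Cartan matrix, the difficulty is to find such a module behind a real element of $\B$. The simple modules over a quiver Hecke algebra of type $\g$ give a different basis in general. The basis $\B$ arises instead by \emph{folding} (\cite{Lu,Mc19}). Each $b\in\B$ is attached to a simple module $L_b$ over a symmetric quiver Hecke algebra with an automorphism $\sigma$, and the structure constants of $\B$ are traces of $\sigma$ on multiplicity spaces. Composition factors moved by $\sigma$ contribute nothing, and the others may cancel. So $b^2\in q^\Z\B$ does not visibly imply that $L_b\circ L_b$ is simple.

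The results we know in the non-symmetric case concern cluster monomials. McNamara (\cite{Mc21}) lifted them to real simple modules, and Qin (\cite{Q1,Q2}) proved a version of the conjecture for them. Whether all real elements of a quantum unipotent subgroup are cluster monomials is open; see \cite{Sa} for recent progress.

We prove the following for every symmetrizable $\g$.
\begin{enumerate}[{\rm(i)}]
\item An element $b\in\B$ is real if and only if $L_b$ is real (Theorem \ref{th:real}).
\item Leclerc's conjecture holds (Theorem \ref{th:Leclerc}).
\end{enumerate}
In particular, this settles the types $B_n$, $C_n$, $F_4$ and $G_2$ of the original conjecture. It follows that all powers of a real element lie in $q^\Z\B$, and that the expectation of Berenstein and Zelevinsky is correct whenever one factor is real.

The proof of (i) has three steps. First, we attach to $b$ a dual element $b^\vee\in\B$ relative to a large quantum minor $c$. On vectors near $c$, right multiplication by $b$ almost $q$-commutes with its adjoint. This lets us compare the norms of $b^\vee b$ and $cb^2$. If $b$ is real, we find that $c$ is the only term of lowest degree in $b^\vee b$ (Proposition \ref{prop:dual}). Second, we show that no cancellation occurs at the vertices of Newton polytopes (Theorem \ref{th:vertex}). Third, a weighted average of the degrees of the vertex terms of $b^\vee b$ equals the degree of $c$ (Lemma \ref{lem:average}). Hence $c$ is itself a vertex term, and this forces $L_b\circ L_b$ to be simple.

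Given (i), the R-matrices of $L_b$ yield the conjecture up to the signs of the two extreme coefficients. To fix the signs, we use the affinization to locate the head of $L_b\circ L_{b'}$ at a vertex.

Several ingredients have antecedents. The element $b^\vee$ is a form of the quantum twist of Kimura--Oya (\cite{KO}) and of the duals in localized module categories (\cite{KKOP21}). The comparison of norms was suggested by the bilinear form on bosonic extensions (\cite{KKOP25}) and by the normal operators of Schur quantization (\cite{GT}). Theorem \ref{th:vertex} is an analogue of the valuative independence of theta functions (\cite{CMMM}), and its proof imitates the sum-and-intersection argument for vertices of $F$-polynomials (\cite{Fei}).

Section \ref{sec:pre} collects the known results that we use. Sections \ref{sec:newton} and \ref{sec:dual} treat Newton polytopes and dual modules. The two theorems are proved in Sections \ref{sec:real} and \ref{sec:Leclerc}, and Section \ref{sec:ex} contains examples.

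\section{Preliminaries}\label{sec:pre}

\subsection{Quantum groups}
Let $\{\al_i\}_{i\in I}$ be the simple roots of $\g$, with $I$ finite and $(\al_i,\al_i)\in2\Z_{>0}$. Let $(a_{ij})$ be the Cartan matrix, $W$ the Weyl group, $\rl_+=\sum_i\Z_{\ge0}\al_i$ and $q_i=q^{(\al_i,\al_i)/2}$. We write $\ff=\bigoplus_{\beta\in\rl_+}\ff_\beta$ for $U_q^-(\g)$ over $\C(q)$, with generators $f_i$ of weight $\al_i$.

Give $\ff\otimes\ff$ the product $(x\otimes y)(x'\otimes y')=q^{-(\wt y,\wt x')}xx'\otimes yy'$, and let $\Delta\colon\ff\to\ff\otimes\ff$ be the algebra homomorphism with $\Delta f_i=f_i\otimes1+1\otimes f_i$. Lusztig's symmetric bilinear form is determined by
$$(1,1)=1,\qquad (f_i,f_j)=\delta_{ij}(1-q_i^2)^{-1},\qquad (xy,z)=(x\otimes y,\Delta z).$$
The basis $\B=\bigsqcup_\beta\B_\beta$ is dual to the lower global basis. We use the following facts (\cite{K91,K93,Lu}).

The structure constants of $\B$ lie in $\Z[q^{\pm1}]$. The anti-automorphism $*$ fixing the $f_i$ preserves the form and $\B$. The map $x\mapsto\bar x$ which fixes $\B$ and sends $q$ to $q^{-1}$ satisfies
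\begin{equation}\label{eq:bar}
\overline{xy}=q^{(\wt x,\wt y)}\,\bar y\,\bar x .
\end{equation}
Let $\OO\subset\C(q)$ be the local ring at $q=0$ and $\LL=\bigoplus_{b\in\B}\OO b$. We have $(b,b')\in\delta_{b,b'}+q\OO$. Hence, for $x=\sum x_bb$ with $x_b\in\Q(q)$,
\begin{equation}\label{eq:norm}
\text{if $(x,x)\in\OO$, then $x\in\LL$ and $(x,x)|_{q=0}=\textstyle\sum_bx_b(0)^2$.}
\end{equation}

For $x\in\ff$, let $\rho_x$ be right multiplication by $x$ and $\rho_x^\dagger$ its adjoint. The operators $\rho_i=\rho_{f_i}$ satisfy
\begin{equation}\label{eq:boson}
\rho_i^\dagger\rho_j=q^{-(\al_i,\al_j)}\rho_j\rho_i^\dagger+\delta_{ij}(1-q_i^2)^{-1}.
\end{equation}
Set $\ff^{(m)}=\bigcap_i\ker(\rho_i^\dagger)^{m+1}$ and $\kappa=\max_{i,j}|a_{ij}|$.

\begin{lemma}\label{lem:est}
If $x\in\LL\cap\ff^{(m)}$, then $\rho_ix$ and $\rho_i^\dagger x$ belong to $q_i^{-m}\LL\cap\ff^{(m+\kappa)}$.
\end{lemma}
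\begin{proof}
Since $\LL$ is the crystal lattice, $x=\sum_{k\le m}x_kf_i^{(k)}$ with $x_k\in\LL\cap\ker\rho_i^\dagger$. The operators $\rho_i$ and $\rho_i^\dagger$ send $x_kf_i^{(k)}$ to $[k+1]_i\,x_kf_i^{(k+1)}$ and $q_i^{1-k}(1-q_i^2)^{-1}x_kf_i^{(k-1)}$. Both lie in $q_i^{-m}\LL$.

By \eqref{eq:boson}, $\rho_ix\in\ff^{(m+1)}$. For $j\ne i$, the Serre relations express $(\rho_j^\dagger)^k\rho_i^\dagger$ as a linear combination of the operators $(\rho_j^\dagger)^s\rho_i^\dagger(\rho_j^\dagger)^{k-s}$ with $s\le\kappa$. Hence $\rho_i^\dagger x\in\ff^{(m+\kappa)}$.
\end{proof}

\subsection{Quiver Hecke algebras}
We follow the conventions of \cite[\S1]{KP} for a quiver Hecke algebra $R$, its generators $e(\nu)$, $x_k$, $\tau_k$, the convolution product $\circ$, the grading shift $q$ and the graded space $\HOM$. Modules are graded. A simple module $M$ is \emph{real} if $M\circ M$ is simple. We write $\ch$ for the $q$-character at $q=1$, and $\Res_{\beta,\gamma}X=e(\beta,\gamma)X$.

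If $R$ is of type $\g$, a finite-dimensional module $X$ has a class $[X]\in\ff$ given by $([X],f_{\nu_1}\cdots f_{\nu_m})=\dim_qe(\nu)X$. This class is multiplicative, and the classes of the self-dual simple modules form a basis of $\ff$ (\cite{KL}).

\subsection{Folding}
By \cite[14.1]{Lu}, there is a finite quiver with vertex set $\tI$ and an automorphism $\sigma$ with the following properties. The set of $\sigma$-orbits in $\tI$ is $I$, and no arrow joins two vertices of one orbit. If $\tilde\g$ is the symmetric Kac--Moody algebra of the quiver, then $\al_i\mapsto\sum_{j\in i}\tilde\al_j$ is an isometry onto the $\sigma$-fixed part of its root lattice. We use it as an identification. Likewise, $s_i=\prod_{j\in i}s_j$ identifies $W$ with the $\sigma$-fixed part of the Weyl group of $\tilde\g$.

Let $\tR$ be the quiver Hecke algebra of this quiver over $\C$. Its parameters are $(v-u)^{d_{jk}}(u-v)^{d_{kj}}$, where $d_{jk}$ counts the arrows $j\to k$. The automorphism $\sigma$ acts on $\tR$. For $\beta\in\rl_+$, an \emph{equivariant} module is a module over $\tR(\beta)\rtimes\langle\sigma\rangle$.

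\begin{theorem}[{\cite[Ch.\ 12--14]{Lu}, \cite{R,VV}, \cite{Mc19}}]\label{th:fold}
There is a bijection $b\mapsto L_b$ from $\B$ to the isomorphism classes of $\sigma$-stable self-dual simple $\tR$-modules, and there are equivariant structures on the $L_b$, with the following properties. Let $P_b$ be the equivariant projective cover of $L_b$. For a finitely generated equivariant module $X$, set
$$[X]=\sum_{b\in\B}\sum_{k\in\Z}q^k\operatorname{tr}\bigl(\sigma,\HOM(P_b,X)_k\bigr)\,b,$$
and define classes of modules over $\tR(\beta)\otimes\tR(\gamma)$ in the same way. Then
\begin{enumerate}[{\rm(i)}]
\item $[X\circ Y]=[X][Y]$,
\item $[\Res_{\beta,\gamma}X]$ is the component of $\Delta[X]$ in $\ff_\beta\otimes\ff_\gamma$,
\item $([P_b],b')=\delta_{b,b'}$.
\end{enumerate}
\end{theorem}

Thus the coefficient of $q^kb$ in $[X]$ is a sum of $[X:q^kL_b]$ roots of unity. The theorem includes the case $\sigma=\mathrm{id}$, $\g=\tilde\g$.

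\subsection{R-matrices}
Let $M$ and $N$ be simple $\tR$-modules of weights $\beta$ and $\gamma$. The affinization of $M$ is $M_z=\C[z]\otimes M$, where $\deg z=2$ and $x_k$ acts by $x_k+z$. The normalized R-matrix
$$R^{\rm norm}_{M_z,N}\colon M_z\circ N\longrightarrow N\circ M_z$$
is $\C[z]$-linear and does not vanish at $z=0$. It becomes an isomorphism after inverting $z$ (\cite{KKK}, \cite[Lem.\ 2.9]{KP}). Let $\La(M,N)$ be its degree, and set
$$\tLa(M,N)=\tfrac12\bigl(\La(M,N)+(\beta,\gamma)\bigr),\qquad \de(M,N)=\tfrac12\bigl(\La(M,N)+\La(N,M)\bigr).$$
Then $\de(M,N)\in\Z_{\ge0}$. If $S$ is a composition factor of $N\circ N'$, then $\La(M,S)\le\La(M,N)+\La(M,N')$, and similarly in the first variable (\cite[\S3]{KKKO18}). Moreover $\tLa(M,L(j))=\varepsilon_j^*(M)$, the largest $k$ such that some word of $M$ ends with $j^k$ (\cite[\S3]{KKOP18}).

\begin{prop}[{\cite{KKKO15}, \cite[\S\S3--4]{KKKO18}; cf.\ \cite[Prop.\ 2.10]{KP}}]\label{prop:KKKO}
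Let $M$ and $N$ be self-dual simple $\tR$-modules with $M$ real. Set $m=-\tLa(M,N)$ and $s=m+\de(M,N)$.
\begin{enumerate}[{\rm(i)}]
\item $M\circ N$ is simple if and only if $\de(M,N)=0$. The map $R^{\rm norm}_{M_z,M}|_{z=0}$ is a non-zero scalar, and $\La(M,M)=0$.
\item $M\circ N$ has head $q^m(M\nabla N)$ and socle $q^s(N\nabla M)$, where $M\nabla N$ and $N\nabla M$ are self-dual simple modules.
\item If $\de(M,N)>0$, then $M\nabla N\not\simeq N\nabla M$. Every remaining composition factor is $q^kS$, where $m<k<s$ and $S$ is self-dual and different from these two modules.
\item $\La(M,M\nabla N)=\La(M,N)$. If $\de(M,N)>0$, then $\de(M,M\nabla N)<\de(M,N)$.
\end{enumerate}
\end{prop}

\section{Newton polytopes}\label{sec:newton}

Fix a sequence $\bi=(i_1,\dots,i_r)$ in $I$. An \emph{order} means a translation-invariant total order $\prec$ on $\Q^r$. Examples are the lexicographic order, and the orders which compare the values of a rational linear form and break ties lexicographically.

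\subsection{Leading types}
We treat two cases together:
\begin{enumerate}[{\rm(a)}]
\item $R$ is any quiver Hecke algebra of type $\g$, and $J_k=\{i_k\}$;
\item $R=\tR$, and $J_k\subset\tI$ is the orbit $i_k$.
\end{enumerate}
A \emph{type} is a tuple $\bg=(\gamma_1,\dots,\gamma_r)$, where $\gamma_k$ is a sum of $n_k\ge0$ simple roots indexed by elements of $J_k$. We put $\pi(\bg)=(n_k/|J_k|)_k\in\Q^r$. We identify $\ba\in\Z_{\ge0}^r$ with the type $(a_k\al_{i_k})_k$, so that $\pi(\ba)=\ba$. In case (b), these are exactly the $\sigma$-fixed types.

Set $e_\bg=e(\gamma_1,\dots,\gamma_r)$, $R_\bg=\bigotimes_kR(\gamma_k)$ and $X_\bg=e_\bg X$. The roots indexed by $J_k$ are mutually orthogonal, so $R_\bg$ is Morita equivalent to a tensor product of nil Hecke algebras. Up to shift it has one simple module, of dimension $\prod_kn_k!$. Let $\ell_\bg(X)$ be the length of $X_\bg$ over $R_\bg$. The shuffle formula for characters gives
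\begin{equation}\label{eq:shuffle}
\ell_\bg(X\circ Y)=\sum_{\bg'+\bg''=\bg}\ell_{\bg'}(X)\,\ell_{\bg''}(Y).
\end{equation}
For an order $\prec$ and a finite-dimensional module $X$, define
$$v(X)=\max\{\pi(\bg)\mid X_\bg\ne0\},$$
with $\max\emptyset=-\infty$. Then $v(X\circ Y)=v(X)+v(Y)$, and $v(X)$ is the maximum of $v$ on the composition factors of $X$.

\begin{prop}\label{prop:leading}
Let $S$ be a simple $R$-module with $v(S)\neq-\infty$. There is a unique type $\bg$ such that $S_\bg\ne0$ and $\pi(\bg)=v(S)$. Moreover $\ell_\bg(S)=1$, and $\bg$ determines $S$ up to shift.
\end{prop}
\begin{proof}
Let $\beta$ be the weight of $S$ and put $v=v(S)$. Let $\mathcal J\subset R(\beta)$ be the ideal generated by the idempotents of the types whose image under $\pi$ is $\succ v$. It kills $S$. For types $\bg,\bg'$ of total weight $\beta$ with $\pi(\bg)=\pi(\bg')=v$, we claim that
\begin{equation}\label{eq:claim}
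e_{\bg'}R(\beta)e_\bg\subset\delta_{\bg,\bg'}R_\bg+\mathcal J .
\end{equation}

The two types cut the positions into the same consecutive blocks. Let $p(s)$ be the index of the block containing the position $s$. Over the polynomials in the $x_s$, the left side of \eqref{eq:claim} is spanned by the elements $\tau_ye(\nu)$, where $y$ is a permutation, $\nu$ has type $\bg$ and $y\nu$ has type $\bg'$. We use induction on the length of $y$.

If $p\circ y=p$, then $\bg=\bg'$ and $\tau_ye(\nu)\in R_\bg$. Otherwise set
$$p^+(s)=\max\{p(s),p(y(s))\},\qquad p^-(s)=\min\{p(s),p(y(s))\}.$$
We have $\nu_s\in J_{p(s)}\cap J_{p(y(s))}$. Hence placing each letter $\nu_s$ in the block $p^\pm(s)$ defines a type $\bg^\pm$. Clearly $\bg^++\bg^-=\bg+\bg'$. Also $\pi(\bg^+)\ne\pi(\bg^-)$, because $\sum_sp^+(s)>\sum_sp^-(s)$. Therefore $\pi(\bg^\epsilon)\succ v$ for one sign $\epsilon$.

Let $y_1$ be the permutation which sorts the positions by the pairs $(p^\epsilon(s),s)$. Then $y_1\nu$ has type $\bg^\epsilon$. If $s<s'$ and $y(s)<y(s')$, then $p^\epsilon(s)\le p^\epsilon(s')$, so $y_1(s)<y_1(s')$. Thus every inversion of $y_1$ is an inversion of $y$, and $y=y_2y_1$ with lengths adding. Modulo terms with shorter permutations,
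$$\tau_ye(\nu)\equiv\tau_{y_2}\,e(y_1\nu)\,\tau_{y_1}\in\mathcal J .$$
This proves \eqref{eq:claim}.

Suppose $S_\bg\ne0$. Then $S_{\bg'}=e_{\bg'}R(\beta)e_\bg S$, which vanishes for $\bg'\ne\bg$. The module $S_\bg$ is simple over $e_\bg(R(\beta)/\mathcal J)e_\bg$. By \eqref{eq:claim} this algebra is a quotient of $R_\bg$, so $\ell_\bg(S)=1$. It also has only one simple module up to shift. Hence only one simple $R(\beta)/\mathcal J$-module is not killed by $e_\bg$.
\end{proof}

\subsection{Vertices of the upper global basis}
Put $\wt\ba=\sum_ka_k\al_{i_k}$, and define an alternating form on $\Q^r$ by
$$\omega(\ba,\ba')=\sum_{k<l}(\al_{i_k},\al_{i_l})\,(a_la'_k-a_ka'_l).$$
The \emph{Feigin homomorphism} (\cite{Be}) is
$$\Psi(x)=\sum_{\ba\in\Z_{\ge0}^r}\bigl(x,\,f_{i_1}^{(a_1)}\cdots f_{i_r}^{(a_r)}\bigr)\,t^\ba\qquad(x\in\ff).$$
It is an algebra homomorphism for the product
$$t^\ba t^{\ba'}=q^{-\frac12((\wt\ba,\wt\ba')+\omega(\ba,\ba'))}\,t^{\ba+\ba'}.$$
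Let $\Newt(x)$ be the convex hull of the exponents in $\Psi(x)$. Given an order, let $v(x)$ be the largest exponent and $\lc(x)$ its coefficient. We put $v(x)=-\infty$ if $\Psi(x)=0$. For homogeneous $x,y$ outside $\ker\Psi$, we have $v(xy)=v(x)+v(y)$ and
\begin{equation}\label{eq:lc}
\lc(xy)=q^{-\frac12((\wt x,\wt y)+\omega(v(x),v(y)))}\lc(x)\lc(y).
\end{equation}
A point $\ba\in\Q^r$ lies in $\Newt(x)$ if and only if $\ba\preceq v(x)$ for every order.

We call $\bi$ \emph{long} for $\beta\in\rl_+$ if it is a concatenation of at least $\Ht(\beta)$ enumerations of $I$.

\begin{theorem}\label{th:vertex}
Fix an order.
\begin{enumerate}[{\rm(i)}]
\item We have $v(b)=v(L_b)$ for $b\in\B$. On $\B\setminus\ker\Psi$, the map $v$ is injective and $\lc(b)=\pm1$.
\item Let $x=\sum x_bb\notin\ker\Psi$. Then $v(x)=\max\{v(b)\mid x_b\ne0\}$, and $\lc(x)=x_b\lc(b)$ for the unique $b\in\B$ with $v(b)=v(x)$.
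\item If $\bi$ is long for $\beta$ and $b\in\B_\beta$, then $\Psi(b)\ne0$ and $\lc(b)=1$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i) By Theorem \ref{th:fold}\,(ii), the coefficient of $t^\ba$ in $\Psi(b)$ is the graded trace of $\sigma$ on the multiplicity space of the self-dual simple $\tR_\ba$-module in $(L_b)_\ba$. In particular $v(b)\preceq v(L_b)$.

Suppose $v(L_b)\ne-\infty$. The type given by Proposition \ref{prop:leading} is unique, hence $\sigma$-fixed. So it equals $\ba=v(L_b)\in\Z_{\ge0}^r$. The module $(L_b)_\ba$ is simple and self-dual. Hence the coefficient of $t^\ba$ is a root of unity lying in $\Z[q^{\pm1}]$, that is, $\pm1$. Injectivity follows from the last assertion of Proposition \ref{prop:leading}.

(ii) follows from the injectivity in (i).

(iii) Let $R$ be any quiver Hecke algebra of type $\g$, and $\B'$ the basis of classes of its self-dual simple modules. By case (a) of Proposition \ref{prop:leading}, $v$ is injective on $\B'\setminus\ker\Psi$, with all leading coefficients equal to $1$. So (ii) also holds for $\B'$.

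Let $e_i'$ be the adjoint of left multiplication by $f_i$. In both $\B$ and $\B'$, the highest divided power of $e_i'$ that does not kill a given basis element sends it to a basis element (\cite{K91,KL}). Apply this successively for $i_1,i_2,\dots$. Each enumeration of $I$ lowers the height, until we reach $1$. Hence every element of weight $\beta$ in either basis lies outside $\ker\Psi$ and has lexicographic leading coefficient $1$.

Let $u\in\B'$ have the same lexicographic leading exponent as $b$. By (ii) for the two bases, $u$ exists, it occurs in $b$ with coefficient $1$, and $b$ occurs in $u$. Then (ii) gives $v(u)\preceq v(b)\preceq v(u)$ for every order. Therefore
\begin{equation}\label{eq:same}
\Newt(u)=\Newt(b),
\end{equation}
and $\lc(b)=\lc(u)=1$ for every order.
\end{proof}

\subsection{An averaging lemma}
The next lemma is a piecewise linear version of the fact that a Poisson bracket has integral zero.

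\begin{lemma}\label{lem:average}
Let $P,P'\subset\mathbb R^r$ be rational polytopes with $0\in P+P'$. Then there is an order for which the largest vertices $p$ of $P$ and $p'$ of $P'$ satisfy $\omega(p',p)\ge0$.
\end{lemma}
\begin{proof}
A vertex of $P+P'$ is uniquely a sum $p+p'$ with $p\in P$ and $p'\in P'$, and these are the largest vertices for a suitable order. So it suffices to find a vertex with $\omega(p',p)\ge0$. The smallest face of $P+P'$ containing $0$ is the sum of a face of $P$ and a face of $P'$. Passing to these faces, we may assume that $0$ is an interior point of $P+P'$ in its linear span $V$.

Choose $p_0\in P$ with $-p_0\in P'$. If $V=0$, take $p=p_0$ and $p'=-p_0$. Otherwise, note that $P-p_0$ and $P'+p_0$ lie in $V$, and define for $\xi\in V^*$
$$h(\xi)=\max_{P-p_0}\xi,\qquad H(\xi)=\max_{P+P'}\xi .$$
Both functions are piecewise linear, and $\phi=e^{-H}$ decays exponentially. For almost all $\xi$, the gradient $\nabla H(\xi)\in V$ is a vertex $p_\xi+p'_\xi$ of $P+P'$, and $p_\xi=p_0+\nabla h(\xi)$. Since $\omega$ is alternating,
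$$\int_{V^*}\omega(p'_\xi,p_\xi)\,\phi\,d\xi=\int_{V^*}\omega(\nabla H,p_\xi)\,\phi\,d\xi=\int_{V^*}\omega(p_0+\nabla h,\nabla\phi)\,d\xi .$$
In linear coordinates we have $\int\partial_k\phi=0$ and $\int\partial_kh\,\partial_l\phi=\int\partial_lh\,\partial_k\phi$. The second identity follows by mollifying $h$ and integrating by parts. So the displayed integral is zero. Since $\phi>0$, the values $\omega(p'_\xi,p_\xi)$ cannot all be negative.
\end{proof}

\section{Dual modules}\label{sec:dual}

In this section we fix $\beta\in\rl_+$.

\subsection{Extremal modules}
For an integer $n>0$, let $\la=\la_n$ be a dominant weight of $\tilde\g$ with $(\la,\tilde\al_j)=n$ for all $j\in\tI$. We take $\la_n=n\la_1$. Let $V(\la)$ be the irreducible $\tilde\g$-module with highest weight vector $u_\la$, and let $u_{w\la}$ denote its extremal vectors. We fix $w\in W$ such that, for every $n$,
\begin{equation}\label{eq:Dem}
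V(\la)_{\la-\beta}+V(\la)_{\la-2\beta}\subset U(\tilde{\mathfrak n}^+)\,u_{w\la}.
\end{equation}
Such an element exists. Indeed, for any word $(j_1,\dots,j_k)$ in $\tI$, the vectors $f_{j_1}^{a_1}\cdots f_{j_k}^{a_k}u_\la$ span the Demazure module attached to the Demazure product of the word. It is enough to run through $\tI$ sufficiently many times, orbit by orbit. The Demazure product is then $\sigma$-fixed.

Let $\tR^\la(\gamma)$ be the cyclotomic quotient of $\tR(\gamma)$ by the $n$-th power of the last variable $x_k$. Put
$$\mu=\la-w\la,\qquad d(\gamma)=(\la,\gamma)-\tfrac12(\gamma,\gamma).$$
We need the following known facts.
\begin{enumerate}[{\rm(C1)}]
\item The functors $E_j\colon X\mapsto e(\tilde\al_j,\gamma-\tilde\al_j)X$ preserve projective $\tR^\la$-modules. The complexified Grothendieck group of projective $\tR^\la$-modules at $q=1$ is $V(\la)$. Here $E_j$ induces $e_j$, and $\tR^\la e(\nu)$ corresponds to $f_{\nu_1}\cdots f_{\nu_m}u_\la$ (\cite{KK}).
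\item $\tR^\la(\gamma)$ is a symmetric algebra with a trace of degree $-2d(\gamma)$ (\cite[\S3]{SVV}). So if $P_S^\la$ is the projective cover of a self-dual simple $\tR^\la(\gamma)$-module $S$, then $q^{-d(\gamma)}P_S^\la$ is self-dual.
\item $\tR^\la(\mu)$ is a matrix algebra. Its self-dual simple module $C_\la$ corresponds to $u_{w\la}$ and satisfies $\varepsilon_j^*(C_\la)\le n$. Moreover $C_\la\circ C_\la\simeq C_{2\la}$ up to shift (\cite{KK}, \cite[\S10]{KKKO18}).
\end{enumerate}
The module $C_\la$ is $\sigma$-stable, so $C_\la=L_c$ for some $c\in\B_\mu$. From now on, $n$ is so large that all simple modules of weight $\beta$ or $2\beta$ factor through $\tR^\la$.

\begin{definition}
Let $\gamma\in\{\beta,2\beta\}$, let $\mathfrak r$ be the radical of $\tR^\la(\gamma)$, and put $Z=\Res_{\mu-\gamma,\gamma}C_\la$. We define $\tR(\mu-\gamma)$-modules $S^\vee=S^{\vee,\la}$ by
$$Z/\mathfrak rZ=\bigoplus_Sq^{-d(\gamma)}\,S^\vee\otimes S,$$
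where $S$ runs over the self-dual simple $\tR(\gamma)$-modules.
\end{definition}

The module $L_b^\vee$ inherits an equivariant structure from $C_\la$ and $L_b$.

\begin{lemma}\label{lem:dual}\hfill
\begin{enumerate}[{\rm(i)}]
\item $S^\vee$ is non-zero, and its $q$-character is invariant under $q\mapsto q^{-1}$. Up to shift, $C_\la$ is a composition factor of $S\circ S^\vee$.
\item If $S$ has weight $\beta$, then, with ungraded multiplicities,
$$\ch\bigl(S^{\vee,\la}\circ S^{\vee,\la}\bigr)=\sum_T[S\circ S:T]\,\ch T^{\vee,2\la}.$$
\item The component of $\Delta c$ in $\ff_{\mu-\beta}\otimes\ff_\beta$ is $q^{-d(\beta)}\sum_{b\in\B_\beta}[L_b^\vee]\otimes[P^\la_{L_b}]$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (C1) and (C3), $Z$ is projective over $\tR^\la(\gamma)$. Hence, for a word $\nu=(\nu_1,\dots,\nu_m)$ of weight $\mu-\gamma$,
$$E_{\nu_m}\cdots E_{\nu_1}C_\la\simeq\bigoplus_Se(\nu)S^\vee\otimes q^{-d(\gamma)}P_S^\la .$$
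The left side is self-dual, so (C2) gives the invariance in (i).

A finite-dimensional $\tR^\la$-module $X$ defines a linear form $\chi_X$ on $V(\la)$ by $P\mapsto\dim\HOM(P,X)$. The isomorphism above shows that
\begin{equation}\label{eq:chi}
\dim e(\nu)S^\vee=\chi_S(e_{\nu_m}\cdots e_{\nu_1}u_{w\la}).
\end{equation}
By \eqref{eq:Dem}, $S^\vee\ne0$. The coinduced module of $S^\vee\otimes S$ is a shift of $S\circ S^\vee$ (\cite{LV}). So the surjection from $Z$ onto a shift of $S^\vee\otimes S$ gives a non-zero homogeneous map $C_\la\to S\circ S^\vee$. This proves (i).

The embedding $V(2\la)\subset V(\la)\otimes V(\la)$ sends $u_{2w\la}$ to $u_{w\la}\otimes u_{w\la}$. By the shuffle formula, $\chi_S\otimes\chi_S$ restricts to the form $\sum_T[S\circ S:T]\chi_T$ on $V(2\la)$. Evaluating at $e_{\nu_m}\cdots e_{\nu_1}u_{2w\la}$ and using \eqref{eq:chi} gives (ii).

Finally, since $Z$ is projective, multiplication induces isomorphisms
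$$\mathfrak r^kZ/\mathfrak r^{k+1}Z\simeq(\mathfrak r^k/\mathfrak r^{k+1})\otimes_{\tR^\la(\gamma)}Z/\mathfrak rZ\simeq\bigoplus_Sq^{-d(\gamma)}S^\vee\otimes\bigl(\mathfrak r^kP_S^\la/\mathfrak r^{k+1}P_S^\la\bigr).$$
They are equivariant. The summands for which $S$ is not $\sigma$-stable contribute nothing to the class. Now (iii) follows from Theorem \ref{th:fold}\,(ii).
\end{proof}

\subsection{Comparison of norms}
We let $n$ tend to infinity, with $\beta$ and $w$ fixed. For elements of $\ff$ depending on $n$, we call $x$ \emph{bounded} if $x\in q^{-k}\LL$ for some $k$ independent of $n$. We write $x\approx y$ if $x-y\in q^{k_n}\LL$ with $k_n\to\infty$. We use the same notation for scalars.

For homogeneous $x\in\ff$ independent of $n$, put
$$X_x=q^{(\la,\wt x)}\rho_x,\qquad X_x^\dagger=q^{(\la,\wt x)}\rho_x^\dagger .$$

\begin{lemma}\label{lem:normal}
Let $U$ and $U'$ be fixed products of operators of the form $X_x$ and $X_x^\dagger$.
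\begin{enumerate}[{\rm(i)}]
\item $Uc$ is bounded.
\item $UX_x^\dagger X_yU'c\approx q^{-(\wt x,\wt y)}\,UX_yX_x^\dagger U'c$.
\item For $b\in\B$, we have $(X_bc,X_bc)\in\{0,1\}+q\OO$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i) and (ii), it is enough to treat products of $X_{f_i}=q_i^n\rho_i$ and $X_{f_i}^\dagger=q_i^n\rho_i^\dagger$. By (C3), $c\in\LL\cap\ff^{(n)}$. So (i) follows by applying Lemma \ref{lem:est} repeatedly. By \eqref{eq:boson},
$$X_{f_i}^\dagger X_{f_j}-q^{-(\al_i,\al_j)}X_{f_j}X_{f_i}^\dagger=\delta_{ij}\,q_i^{2n}(1-q_i^2)^{-1},$$
so (ii) follows from (i).

For (iii), note that $L_b$ is a composition factor of some $L(j_1)\circ\cdots\circ L(j_k)$, up to shift. Hence
$$\tLa(C_\la,L_b)\le\sum_s\varepsilon^*_{j_s}(C_\la)\le nk=(\la,\wt b).$$
Since $C_\la$ is real, Proposition \ref{prop:KKKO} shows that $X_bc=q^{(\la,\wt b)}[C_\la\circ L_b]$ is congruent modulo $q\LL$ to $0$ or to an element of $\pm\B$.
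\end{proof}

\begin{prop}\label{prop:dual}
Let $b\in\B_\beta$, and let $n$ be sufficiently large.
\begin{enumerate}[{\rm(i)}]
\item $L_b^\vee\simeq L_{b^\vee}$ as $\tR$-modules, for some $b^\vee\in\B$.
\item If $b$ is real, then $q^{d(\beta)}\,b^\vee b\equiv\pm c\pmod{q\LL}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $h=(\beta,\beta)$ and $y_b=q^{-h/2}X_b^\dagger c=q^{d(\beta)}\rho_b^\dagger c$. By Lemma \ref{lem:dual}\,(iii),
$$y_b=\sum_{u\in\B_\beta}\bigl([P^\la_{L_u}],b\bigr)\,[L_u^\vee].$$
The cyclotomic ideal is generated in degree $2n$, and the grading of $\tR(\beta)$ is bounded below. So $[P^\la_{L_u}]\approx[P_u]$, and $([P^\la_{L_u}],b)\approx\delta_{u,b}$ by Theorem \ref{th:fold}\,(iii). Inverting this matrix, we get
\begin{equation}\label{eq:approx}
[L_b^\vee]=y_b+\sum_{u\in\B_\beta}\epsilon_uy_u\qquad\text{with scalars }\epsilon_u\approx0 .
\end{equation}
Lemma \ref{lem:normal} now gives
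\begin{equation}\label{eq:one}
\bigl([L_b^\vee],[L_b^\vee]\bigr)\approx(y_b,y_b)=q^{-h}(c,X_bX_b^\dagger c)\approx(X_bc,X_bc)\in\{0,1\}+q\OO .
\end{equation}

(i) The argument so far applies equally to $\tilde\g$ with the trivial automorphism. Hence \eqref{eq:one} also holds for the ordinary class of $L_b^\vee$ in $U_q^-(\tilde\g)$. By Lemma \ref{lem:dual}\,(i), this class is non-zero, and its coefficients are elements of $\Z_{\ge0}[q^{\pm1}]$ invariant under $q\mapsto q^{-1}$. By \eqref{eq:norm}, one coefficient is $1$ and the others vanish. So $L_b^\vee$ is simple and self-dual. It is $\sigma$-stable by construction.

(ii) We return to the given $\sigma$. By (i), $[L_b^\vee]=\zeta b^\vee$ for a root of unity $\zeta$. The coefficients of $y_b$ lie in $\Q(q)$, so $\zeta=\pm1$ by \eqref{eq:approx}. Put
$$x=q^{-h}X_bX_b^\dagger c=q^{-h/2}X_by_b .$$
By \eqref{eq:approx} and Lemma \ref{lem:normal}\,(i), $x\approx\zeta q^{d(\beta)}b^\vee b$.

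Since $b$ is real, \eqref{eq:bar} shows that $b^2=q^{-h/2}b_2$ with $b_2\in\B$. Thus $X_b^2=q^{-h/2}X_{b_2}$. Applying Lemma \ref{lem:normal}\,(ii) three times, we obtain
$$(x,x)=q^{-2h}\bigl(c,X_bX_b^\dagger X_bX_b^\dagger c\bigr)\approx q^{h}\bigl(X_b^2c,X_b^2c\bigr)=(X_{b_2}c,X_{b_2}c)\in\{0,1\}+q\OO .$$
On the other hand,
$$(x,c)=(y_b,y_b)\approx(b^\vee,b^\vee)\in1+q\OO .$$
By \eqref{eq:norm}, $x\equiv c\pmod{q\LL}$.
\end{proof}

\section{Real elements}\label{sec:real}

We keep the notation of Section \ref{sec:dual}. In this section, $\bi=(i_1,\dots,i_r)$ is a reduced expression of $w$. Set $\eta_k=s_{i_{k+1}}\cdots s_{i_r}\la$, and define $\bfm\in\Z_{\ge0}^r$ by $\eta_{k-1}=\eta_k-m_k\al_{i_k}$. The vector $u_{w\la}$ is obtained from $u_\la$ by a product of divided powers of type $\bfm$. So $(C_\la)_\bfm\ne0$ by (C1). Together with Lemma \ref{lem:dual}\,(i), this gives, for every order and every self-dual simple $S$ of weight $\beta$ or $2\beta$,
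\begin{equation}\label{eq:ineq}
\bfm\preceq v(C_\la)\preceq v(S)+v(S^{\vee,\la}).
\end{equation}
In particular, none of these values is $-\infty$.

\begin{lemma}\label{lem:central}
For all $\ba\in\Z^r$, we have $\omega(\bfm,\ba)=(\la+w\la,\wt\ba)$.
\end{lemma}
\begin{proof}
The coefficient of $a_k$ on the left is
$$\Bigl(\al_{i_k},\ \sum_{l>k}m_l\al_{i_l}-\sum_{l<k}m_l\al_{i_l}\Bigr)=\bigl(\al_{i_k},\ (\la-\eta_k)-(\eta_{k-1}-w\la)\bigr).$$
Since $\eta_{k-1}=s_{i_k}\eta_k$, we have $(\al_{i_k},\eta_k+\eta_{k-1})=0$.
\end{proof}

\begin{theorem}\label{th:real}
For $b\in\B_\beta$, the following conditions are equivalent.
\begin{enumerate}[{\rm(a)}]
\item $b$ is real.
\item For all large $n$, there is an order such that $v(b^\vee)+v(b)=v(c)$.
\item $L_b$ is a real simple module.
\end{enumerate}
\end{theorem}
\begin{proof}
(a)$\Rightarrow$(b). By \eqref{eq:ineq} and Theorem \ref{th:vertex}\,(i), we have $\bfm\in\Newt(b^\vee)+\Newt(b)$. Apply Lemma \ref{lem:average} to $P=\Newt(b)$ and $P'=\Newt(b^\vee)-\bfm$. We obtain an order such that
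$$k:=\omega\bigl(v(b^\vee)-\bfm,\,v(b)\bigr)\ge0 .$$
By Lemma \ref{lem:central},
$$(\mu-\beta,\beta)+\omega(\bfm,v(b))=(\la-w\la-\beta,\beta)+(\la+w\la,\beta)=2d(\beta).$$
So \eqref{eq:lc} gives
$$\lc\bigl(q^{d(\beta)}b^\vee b\bigr)=\pm q^{-k/2}\notin q\OO .$$
By Theorem \ref{th:vertex}\,(ii), this is, up to sign, the coefficient in $q^{d(\beta)}b^\vee b$ of an element $u\in\B$ with $v(u)=v(b^\vee)+v(b)$. By Proposition \ref{prop:dual}\,(ii), the only basis element whose coefficient is not in $q\OO$ is $c$. Hence $u=c$.

(b)$\Rightarrow$(c). Put $M=L_b$, so that $v(M)+v(M^{\vee,\la})=v(C_\la)$. Let $T$ be a composition factor of $M\circ M$, shifted to be self-dual. Then $v(T)\preceq2v(M)$. By Lemma \ref{lem:dual}\,(ii), also $v(T^{\vee,2\la})\preceq2v(M^{\vee,\la})$. Now \eqref{eq:ineq} for $2\la$ gives
$$2v(C_\la)=v(C_{2\la})\preceq v(T)+v(T^{\vee,2\la})\preceq2v(M)+2v(M^{\vee,\la})=2v(C_\la).$$
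Therefore $v(T)=2v(M)$ for every $T$. On the other hand, Proposition \ref{prop:leading} and \eqref{eq:shuffle} give
$$\sum_{\pi(\bg)=2v(M)}\ell_\bg(M\circ M)=1 .$$
Each composition factor contributes at least $1$ to this sum. So $M\circ M$ is simple.

(c)$\Rightarrow$(a). By Theorem \ref{th:fold}, $b^2\in\pm q^\Z\B$. The sign is $+$ by \eqref{eq:lc} and Theorem \ref{th:vertex}\,(iii), applied to a sequence which is long for $2\beta$.
\end{proof}

\section{Leclerc's conjecture}\label{sec:Leclerc}

\subsection{Degrees of R-matrices}
In this section, $\bi$ is long for all the finitely many weights that occur in a given argument. We write $v_{\rm lex}$ for $v$ in the lexicographic order.

\begin{lemma}\label{lem:aff}
Let $b,b'\in\B$ and $\ba=v_{\rm lex}(b)$. Let $\ba'$ be an exponent of $\Psi(b')$.
\begin{enumerate}[{\rm(i)}]
\item $\omega(\ba,\ba')\le\La(L_b,L_{b'})$.
\item If $b'=b$ is real and $\ba'\ne\ba$, then $\omega(\ba,\ba')<0$.
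\end{enumerate}
\end{lemma}
\begin{proof}
Put $M=L_b$ and $N=L_{b'}$, so that $N_{\ba'}\neq0$. Put $\bg=\ba+\ba'$. The Mackey filtration (\cite{KL}) of $(M_z\circ N)_\bg$ has as subquotients shifts of the $\tR_\bg$-modules induced from $(M_z)_{\bg'}\otimes N_{\bg''}$, where $\bg'+\bg''=\bg$. Terms with lexicographically larger $\pi(\bg')$ lie lower in the filtration. By Proposition \ref{prop:leading}, the term with $(\bg',\bg'')=(\ba,\ba')$ is a submodule $Y$. Likewise, the term induced from $N_{\ba'}\otimes(M_z)_\ba$ is a quotient $Y'$ of $(N\circ M_z)_\bg$. The normalized R-matrix gives a $\C[z]$-linear map of degree $\La(M,N)$,
$$\varphi\colon Y\hookrightarrow(M_z\circ N)_\bg\longrightarrow(N\circ M_z)_\bg\twoheadrightarrow Y'.$$

The two induced modules are free over $\C[z]$ with the same graded rank, because the simple roots within a block are equal or orthogonal. Their shifts are $-\sum_{k<l}(\al_{i_k},\al_{i_l})a_la'_k$ and $-\sum_{k<l}(\al_{i_k},\al_{i_l})a_ka'_l$. Hence
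\begin{equation}\label{eq:YY}
\dim_qY'=q^{\omega(\ba,\ba')}\dim_qY .
\end{equation}

We claim that $\varphi$ is injective. Specialize $z=1$. The sum of the $x_s$ over the $k$-th block is central in $\tR_\bg$. On each term of either filtration, its only eigenvalue is the number of strands of $M$ in that block. By Proposition \ref{prop:leading}, these eigenvalues distinguish $Y$ and $Y'$ from all the other terms. So $Y$ and $Y'$ become identified with corresponding generalized eigenspaces. The R-matrix is invertible at $z=1$, and hence so is $\varphi$. This proves the claim.

Comparing lowest degrees in \eqref{eq:YY} now gives (i).

In (ii), $M=N$ is real by Theorem \ref{th:real}. So the R-matrix has degree $0$ and is a scalar at $z=0$. At $z=0$ the two filtrations coincide, and $Y$ and $Y'$ are distinct terms. Thus $\varphi$ vanishes at $z=0$. Then $z^{-1}\varphi$ is injective of degree $-2$, and $\omega(\ba,\ba')\le-2$.
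\end{proof}

The map $z^{-1}\varphi$ is a component of the divided difference of the normalized R-matrix, which is the operator used to build duality data in \cite[\S4.2]{KP}.

\begin{prop}\label{prop:head}
Let $b,b'\in\B$ with $b$ real, and put $\ba=v_{\rm lex}(b)$. Consider the order which compares the values of $\omega(\ba,\cdot)$ and breaks ties lexicographically. Then $v(b)=\ba$, and
$$\La(L_b,L_{b'})=\omega\bigl(\ba,v(b')\bigr)=\max_{\Newt(b')}\omega(\ba,\cdot).$$
\end{prop}
\begin{proof}
Put $M=L_b$ and $N_0=L_{b'}$. The module $M$ is real by Theorem \ref{th:real}. Lemma \ref{lem:aff} gives $v(b)=\ba$ and $\omega(\ba,v(b'))\le\La(M,N_0)$.

Define $N_{k+1}=M\nabla N_k$. These modules are $\sigma$-stable, say $N_k=L_{u_k}$. By Proposition \ref{prop:KKKO}, $\La(M,N_k)=\La(M,N_0)$ for all $k$, and $M\circ N_k$ is simple for some $k$. For this $k$ we have $bu_k\in\pm q^{-\tLa(M,N_k)}\B$. So \eqref{eq:lc} in the lexicographic order gives $\La(M,N_k)=\omega(\ba,v_{\rm lex}(u_k))$.

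Up to shift, $N_k$ is a composition factor of $M^{\circ k}\circ N_0$. Hence, in the order of the statement,
$$v_{\rm lex}(u_k)\preceq v(N_k)\preceq k\ba+v(b').$$
Applying $\omega(\ba,\cdot)$ gives $\La(M,N_0)\le\omega(\ba,v(b'))$.
\end{proof}

\subsection{Proof of the conjecture}

\begin{theorem}\label{th:Leclerc}
Let $\g$ be any symmetrizable Kac--Moody algebra, and let $b,b'\in\B$ with $b$ real. Put $m=-\tLa(L_b,L_{b'})$ and $s=m+\de(L_b,L_{b'})$. If $m=s$, then $bb'\in q^m\B$. If $m<s$, then
$$bb'=q^mb_-+q^sb_++\sum_{u\in\B\setminus\{b_-,b_+\}}\gamma_u(q)\,u$$
with distinct $b_-,b_+\in\B$ and $\gamma_u(q)\in q^{m+1}\Z[q]\cap q^{s-1}\Z[q^{-1}]$.
\end{theorem}
\begin{proof}
By Theorem \ref{th:real}, $L_b$ is real, so Proposition \ref{prop:KKKO} applies to $L_b\circ L_{b'}$. Its head and socle are $\sigma$-stable. Write them as $q^mL_{b_-}$ and $q^sL_{b_+}$. Taking classes gives the statement, except that the coefficients of $b_-$ and $b_+$ are so far only known to be $\pm q^m$ and $\pm q^s$.

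Take the order of Proposition \ref{prop:head}. By that proposition, \eqref{eq:lc} and Theorem \ref{th:vertex}\,(iii), we have $\lc(bb')=q^m$. By Theorem \ref{th:vertex}\,(ii) and (iii), some element of $\B$ has coefficient exactly $q^m$ in $bb'$. It can only be $b_-$.

The element $b^*$ is also real. Hence the term of lowest degree in $b^*b'^*=(b'b)^*$ has a positive coefficient, and the same holds in $b'b$. By \eqref{eq:bar}, the term of highest degree in $bb'$ has a positive coefficient. This is the term in $b_+$.
\end{proof}

\begin{corollary}\label{cor:BZ}\hfill
\begin{enumerate}[{\rm(i)}]
\item Let $b,b'\in\B$ with $b$ real. Then $bb'\in q^\Z\B$ if and only if $bb'\in q^\Z b'b$.
\item Every monomial in pairwise $q$-commuting real elements is a real element of $\B$, up to a power of $q$. In particular, $b^2\in q^\Z\B$ implies $b^k\in q^\Z\B$ for all $k$.
\end{enumerate}
\end{corollary}
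\begin{proof}
(i) By \eqref{eq:bar}, $b'b$ is a power of $q$ times $\overline{bb'}$. By Theorem \ref{th:Leclerc}, $\overline{bb'}$ is proportional to $bb'$ exactly when $m=s$.

(ii) The corresponding modules are real, and $\de$ vanishes on each pair of them. By subadditivity and Proposition \ref{prop:KKKO}\,(i), all their convolution products are simple, and hence real. Now apply Theorem \ref{th:Leclerc} repeatedly.
\end{proof}

\begin{corollary}
Let $R$ be a quiver Hecke algebra of type $\g$ over any field and with any parameters. Every real $b\in\B$ is the class of a real simple $R$-module.
\end{corollary}
\begin{proof}
Suppose that $b'\in\B\setminus\{b\}$ has the same weight as $b$ and $\Newt(b')\subset\Newt(b)$. Then $v_{\rm lex}(b)\notin\Newt(b')$ by Theorem \ref{th:vertex}\,(i). Lemma \ref{lem:aff}\,(ii) and Proposition \ref{prop:head} give $\La(L_b,L_{b'})<0$. The same argument for $b^*$, $b'^*$ and the reversed sequence gives $\La(L_{b^*},L_{b'^*})<0$. This number equals $\La(L_{b'},L_b)$, as one sees from the lowest degrees in $b^*b'^*=(b'b)^*$. This contradicts $\de\ge0$.

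So the element $u\in\B'$ in \eqref{eq:same} involves no element of $\B$ other than $b$, and $u=b$. By Corollary \ref{cor:BZ}, the same applies to $b^2$ up to a power of $q$. Hence the simple module with class $b$ is real.
\end{proof}

\begin{remark}
We do not prove the converse of this corollary. In particular, we do not decide whether every real simple module over a non-symmetric quiver Hecke algebra has an affinization in the sense of \cite{KP}. The proof of Proposition \ref{prop:dual} uses \eqref{eq:norm}, which is a property of $\B$.
\end{remark}

\section{Examples}\label{sec:ex}

\begin{example}
Let $\tilde\g$ be of type $A_3$, with middle vertex $2$, and let $\sigma$ exchange the end vertices $1'$ and $1''$. Then $\g$ is of type $B_2$, with $\al_1=\tilde\al_{1'}+\tilde\al_{1''}$. Let $b$ and $b'$ be the elements of $\B$ of weights $\al_1$ and $\al_2$. The module
$$L_b\circ L_{b'}=L(1')\circ L(1'')\circ L(2)$$
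has four composition factors, with shifts $0,1,1,2$. They record on which side of $2$ each of the letters $1'$ and $1''$ stands. The two middle factors are exchanged by $\sigma$, so $bb'=b_-+q^2b_+$. Thus a product in $\B$ can already hide composition factors in rank two. By Theorem \ref{th:real}, a square can never hide all but one of them.
\end{example}

\begin{example}
Let $b\in\B_\beta$ be real, with $\beta\ne0$. Let $\bi$ consist of two copies of a sequence which is long for $\beta$. Then $\ba=v_{\rm lex}(b)$ is supported on the first copy. Its translate $\ba'$ to the second copy is also an exponent of $\Psi(b)$, and $\omega(\ba,\ba')=-(\beta,\beta)$. Lemma \ref{lem:aff}\,(ii) gives $(\beta,\beta)>0$. Hence, in every symmetrizable type, no element of $\B$ whose weight is an imaginary root is real.
\end{example}

\begin{thebibliography}{99}

\bibitem{Be} A. Berenstein, \emph{Group-like elements in quantum groups, and Feigin's conjecture}, arXiv:q-alg/9605016.

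\bibitem{BZ} A. Berenstein and A. Zelevinsky, \emph{String bases for quantum groups of type $A_r$}, Adv. Soviet Math. \textbf{16} (1993).

\bibitem{CMMM} M.-W. Cheung, T. Magee, T. Mandel and G. Muller, \emph{Valuative independence and cluster theta reciprocity}, arXiv:2505.09585.

\bibitem{Fei} J. Fei, \emph{Combinatorics of $F$-polynomials}, Int. Math. Res. Not. (2023).

\bibitem{GT} D. Gaiotto and J. Teschner, \emph{Schur quantization and complex Chern--Simons theory}, preprint (2024).

\bibitem{KK} S.-J. Kang and M. Kashiwara, \emph{Categorification of highest weight modules via Khovanov--Lauda--Rouquier algebras}, Invent. Math. \textbf{190} (2012).

\bibitem{KKK} S.-J. Kang, M. Kashiwara and M. Kim, \emph{Symmetric quiver Hecke algebras and R-matrices of quantum affine algebras}, Invent. Math. \textbf{211} (2018).

\bibitem{KKKO15} S.-J. Kang, M. Kashiwara, M. Kim and S.-j. Oh, \emph{Simplicity of heads and socles of tensor products}, Compos. Math. \textbf{151} (2015).

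\bibitem{KKKO18} \bysame, \emph{Monoidal categorification of cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{K91} M. Kashiwara, \emph{On crystal bases of the $q$-analogue of universal enveloping algebras}, Duke Math. J. \textbf{63} (1991).

\bibitem{K93} \bysame, \emph{The crystal base and Littelmann's refined Demazure character formula}, Duke Math. J. \textbf{71} (1993).

\bibitem{KKOP18} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Monoidal categories associated with strata of flag manifolds}, Adv. Math. \textbf{328} (2018).

\bibitem{KKOP21} \bysame, \emph{Localizations for quiver Hecke algebras}, Pure Appl. Math. Q. \textbf{17} (2021).

\bibitem{KKOP25} \bysame, \emph{Global bases for bosonic extensions of quantum unipotent coordinate rings}, Proc. Lond. Math. Soc. (2025).

\bibitem{KP} M. Kashiwara and E. Park, \emph{Affinizations and R-matrices for quiver Hecke algebras}, J. Eur. Math. Soc. \textbf{20} (2018), 1161--1193.

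\bibitem{KL} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups} I, Represent. Theory \textbf{13} (2009); II, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{KO} Y. Kimura and H. Oya, \emph{Twist automorphisms on quantum unipotent cells and dual canonical bases}, Int. Math. Res. Not. (2021).

\bibitem{LV} A. Lauda and M. Vazirani, \emph{Crystals from categorified quantum groups}, Adv. Math. \textbf{228} (2011).

\bibitem{Le} B. Leclerc, \emph{Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$}, Transform. Groups \textbf{8} (2003), 95--104.

\bibitem{Lu} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{Mc19} P. J. McNamara, \emph{Folding KLR algebras}, J. Lond. Math. Soc. \textbf{100} (2019).

\bibitem{Mc21} \bysame, \emph{Cluster monomials are dual canonical}, arXiv:2112.04109.

\bibitem{Q1} F. Qin, \emph{An analog of Leclerc's conjecture for bases of quantum cluster algebras}, SIGMA \textbf{16} (2020).

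\bibitem{Q2} \bysame, \emph{Dual canonical bases and quantum cluster algebras}, arXiv:2003.13674.

\bibitem{R} R. Rouquier, \emph{Quiver Hecke algebras and 2-Lie algebras}, Algebra Colloq. \textbf{19} (2012).

\bibitem{Sa} H. Sakamoto, \emph{Monoidal analog of cluster-tilting theory and monoidal reachability of acyclic cluster algebras}, arXiv:2611.34918.

\bibitem{SVV} P. Shan, M. Varagnolo and E. Vasserot, \emph{On the center of quiver Hecke algebras}, Duke Math. J. \textbf{166} (2017).

\bibitem{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. \textbf{659} (2011).

\end{thebibliography}

\end{document}
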